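\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\rs}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Multiple equidistribution with a uniform rate]{Multiple equidistribution of translated measures with a rate independent of the order}
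\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the $r$-correlations of measures on horospherical orbits translated by a maximal split torus. The error term decays exponentially in the separation parameter used by Bj\"orklund and Gorodnik, but the exponent is independent of $r$ and the constant is linear in $r$. This is optimal apart from the value of the exponent. The horospherical subgroup need not be abelian, the orbit need not be closed, and the translations range over the whole expanding cone of Shi.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a homogeneous space of a Lie group $G$ with an invariant probability measure $\mu$, and let $\sigma$ be a probability measure carried by an orbit of a unipotent subgroup. Many limit theorems in Diophantine approximation rest on showing that the $r$-correlation
\[
\sigma\big(\phi_1\circ g_1\cdots\phi_r\circ g_r\big):=\int_X\phi_1(g_1x)\cdots\phi_r(g_rx)\,d\sigma(x)
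\]
is close to $\mu(\phi_1)\cdots\mu(\phi_r)$ when the $g_i$ are large and far apart. We study how the error depends on $r$ when the $g_i$ lie in a split torus of arbitrary rank.

The standard example is $X=\SL_{m+n}(\bR)/\SL_{m+n}(\bZ)$, with
\[
U_{m,n}:=\begin{pmatrix}I_m&*\\0&I_n\end{pmatrix},\qquad
g_\bt:=\operatorname{diag}\big(e^{t_1},\ldots,e^{t_m},e^{-t_{m+1}},\ldots,e^{-t_{m+n}}\big),
\]
where $\bt\in\bR_+^{m+n}$ is such that $\det g_\bt=1$. Put $\lfloor\bt\rfloor:=\min_it_i$. For smooth measures on orbits of $U_{m,n}$, Kleinbock and Margulis \cite{KM2} obtained the error $e^{-\delta\lfloor\bt\rfloor}$ when $r=1$. Shi \cite{Shi} treated all $r$, with an exponent independent of $r$, but only for ordered tuples: every increment $\lfloor\bt_{i+1}-\bt_i\rfloor$ has to be large.

Bj\"orklund and Gorodnik \cite{BG} removed the ordering. They worked on a compact orbit $Y$ of $U_{m,n}$, which is a torus, and with \emph{Wiener measures}, that is, measures whose Fourier coefficients satisfy $\|\sigma\|_W:=\sum_\xi|\hat\sigma(\xi)|<\infty$. Their error term is $C_re^{-\delta_r\Delta_r}$, where
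\begin{equation}\label{eq:Delta}
\Delta_r=\Delta_r(\bt_1,\ldots,\bt_r):=\min\big(\lfloor\bt_i\rfloor,\ \|\bt_i-\bt_j\|:\ 1\le i\ne j\le r\big)
\end{equation}
(and $\Delta_1:=\lfloor\bt_1\rfloor$). The exponent they obtain is of size $(r!)^{-2}\lambda^{-r}$ for some $\lambda>1$. The exponent also depends on $r$ in the later decorrelation estimate of Bj\"orklund, Fregoli and Gorodnik \cite{BFG}, and, for $\sigma=\mu$, in the theorem of Bj\"orklund, Einsiedler and Gorodnik \cite{BEG}. For $\sigma=\mu$ in higher rank, the best exponent known to us is of order $1/r$ and is due to Wang \cite{W}.

We show that there is no loss in the exponent. Let $\|\phi\|_\Lip$ be the maximum of $\|\phi\|_\infty$ and the Lipschitz constant of $\phi$, and set
\[
S(\phi_1,\ldots,\phi_r):=\max_i\Big(\|\phi_i\|_\Lip\prod_{j\ne i}\|\phi_j\|_\infty\Big)\le\prod_i\|\phi_i\|_\Lip .
\]

\begin{theorem}\label{th:special}
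Let $Y$ be a compact orbit of $U_{m,n}$. There exist $\delta=\delta(m,n)>0$ and $C=C(Y)>0$ such that for all $r\ge1$, all Wiener probability measures $\sigma$ on $Y$, all $\bt_1,\ldots,\bt_r$ as above, and all bounded Lipschitz functions $\phi_1,\ldots,\phi_r$ on $X$,
\[
\Big|\sigma\Big(\prod_{i=1}^r\phi_i\circ g_{\bt_i}\Big)-\prod_{i=1}^r\mu(\phi_i)\Big|\le C\,r\,\|\sigma\|_W\,S(\phi_1,\ldots,\phi_r)\,e^{-\delta\Delta_r(\bt_1,\ldots,\bt_r)}.
\]
\end{theorem}

We turn to the general case. From now on, $G$ is a connected semisimple Lie group with finite centre and no compact factors, $\Gamma$ is an irreducible lattice, and $X:=G/\Gamma$. Let $U$ be the unipotent radical of a parabolic subgroup $P$ which projects to a proper subgroup of each simple factor. Let $\fa$ be the Lie algebra of a maximal split torus in $P$, and write $g_t:=\exp t$ for $t\in\fa$. We denote by $\Phi$ the restricted root system, by $\alpha^\vee\in\fa$ the coroot of $\alpha\in\Phi$, and by $\Phi(\fu)$ the set of roots occurring in the Lie algebra of $U$. The \emph{expanding cone} of \cite{Shi} is the open cone
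\[
\fa_U^+:=\Big\{\sum\nolimits_{\alpha\in\Phi(\fu)}c_\alpha\alpha^\vee:\ c_\alpha>0\Big\}.
\]
For $t\in\fa_U^+$, let $\lfloor t\rfloor$ be the distance from $t$ to the boundary of this cone, and define $\Delta_r$ as in \eqref{eq:Delta}.

Let $W(U)$ be the Fourier--Stieltjes algebra of $U$ (see \cite{Ey}). It consists of the matrix coefficients $h(u)=\langle\pi(u)\xi,\zeta\rangle$ of unitary representations of $U$, with the norm $\|h\|_W:=\inf\|\xi\|\|\zeta\|$. It contains $C_c^\infty(U)$, and for abelian $U$ the norm is the total variation of the Fourier transform.

\begin{theorem}\label{th:general}
There exists $\delta=\delta(G,\Gamma,U)>0$ with the following property. For all compact sets $Q\subset U$ and $\Omega\subset X$ there is $C>0$ such that
\begin{multline*}
\Big|\int_Uf(u)\prod_{i=1}^r\phi_i(g_{t_i}ux_i)\,du-\int_Uf\,du\cdot\prod_{i=1}^r\mu(\phi_i)\Big|\\
\le C\,r\,\|f\|_W\,S(\phi_1,\ldots,\phi_r)\,e^{-\delta\Delta_r(t_1,\ldots,t_r)}
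\end{multline*}
for all $r\ge1$, all $f\in W(U)$ supported in $Q$, all $t_1,\ldots,t_r\in\fa_U^+$ and $x_1,\ldots,x_r\in\Omega$, and all bounded Lipschitz functions $\phi_1,\ldots,\phi_r$ on $X$.
\end{theorem}

The corresponding result \cite[Theorem 1.2]{BG} requires $U$ to be abelian and the orbit to be compact, and its exponent depends on $r$. For non-abelian $U$, elements of the cone may contract parts of $U$. The estimate \cite[Theorem 1.5]{Shi} is confined to ordered tuples in a subcone which expands a fixed horospherical subgroup contained in $U$. The whole cone was reached only for compact orbits and $r=1$ (see \cite{DKL} and \cite[Theorem 1.6]{Shi}), and Shi left the case $r\ge2$ open. Theorem \ref{th:general} settles it in our setting.

For non-closed orbits, Theorem \ref{th:general} appears to be new even when $r=1$. In that case it gives a rate in the equidistribution theorem of Shah--Weiss \cite{SW} and Shi \cite[Theorem 1.4]{Shi}. For instance, let $U$ be the upper triangular unipotent subgroup of $\SL_5(\bR)$. The vector $(1,10,-9,2,-4)$ lies in $\fa_U^+$, but it expands no non-trivial horospherical subgroup contained in $U$.

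The form of our error term cannot be improved.

\begin{proposition}\label{prop:sharp}
There exist $c_*,C_*>0$ such that for all $r\ge2$ and $\Delta>0$ there are $t_1,\ldots,t_r\in\fa_U^+$ with $\Delta_r(t_1,\ldots,t_r)=\Delta$, and functions with $\|\phi_i\|_\infty=\|\phi_i\|_\Lip=1$, for which
\[
\Big|\sigma\Big(\prod_{i=1}^r\phi_i\circ g_{t_i}\Big)-\prod_{i=1}^r\mu(\phi_i)\Big|\ge c_*\min\big(1,\,re^{-C_*\Delta}\big)
\]
for every probability measure $\sigma$ on $X$.
\end{proposition}

Thus the worst error for normalized functions lies between multiples of $\min(1,re^{-C_*\Delta})$ and $\min(1,re^{-\delta\Delta})$. In Section \ref{sec:sharp} we also deduce multiple mixing of $\mu$ with a uniform exponent, and we treat arbitrary integrable densities $f$. We do not compute $\delta$: in the full generality of Theorem \ref{th:general}, one step of the proof is a compactness argument. Nor do we treat translations near the boundary of the cone, which are the subject of \cite{BFG}.

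The proof has two independent parts. The first passes from $r=1$ to all $r$. It uses averaging along a root subgroup and the Cauchy--Schwarz inequality, as in \cite{BEG,BG}. The new point is to induct on $\dim\fa$ rather than on $r$. The second part proves the case $r=1$ by showing that the translated measure has almost full dimension at a suitable scale. It is a finite-scale analogue of the entropy arguments of Margulis--Tomanov \cite{MT} and Einsiedler--Katok \cite{EK}. Submodularity, on which it relies, was used for related dimension estimates by B\'enard--He \cite{BH1,BH2} and Lin \cite{Lin}. The passage from large dimension to equidistribution follows an idea of Venkatesh \cite{V}; see also \cite[Section 5]{LMWY}.

\section{General results}\label{sec:general}

Let $\fg=\bigoplus_{\gamma\in\Phi_0}\fg_\gamma$, with $\Phi_0:=\Phi\cup\{0\}$, be the weight decomposition under $\fa$, and let $\rs_\alpha$ be the reflection in $\alpha\in\Phi$. We call a set $V\subset\Phi$ \emph{generating} if every root is the image of an element of $V$ under a product of reflections $\rs_\alpha$ with $\alpha\in V$. Let $X_\eps$ be the set of $x\in X$ such that $g\mapsto gx$ is injective on the open $\eps$-ball about the identity.

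We fix a large constant $L=L(G)$, specified in Section \ref{sec:dim}. Given $\Lambda\ge1$, $\kappa_0>0$ and a generating set $V$, consider the following conditions on a Borel probability measure $\nu$ on $X$. Measures are normed by total variation.
\begin{itemize}
\item For all $\alpha\in V$ and $w\in\fg_\alpha$ with $\|w\|\le e^{L\Lambda}$,
\begin{equation}\tag{INV}\label{INV}
\|\exp(w)_*\nu-\nu\|\le e^{-L\Lambda}.
\end{equation}
\item For all $s\in\fa$ with $\|s\|\le L\Lambda$ and all $\eps>0$,
\begin{equation}\tag{ND}\label{ND}
(g_s)_*\nu(X\setminus X_\eps)\le\Lambda\,\eps^{\kappa_0}.
\end{equation}
\end{itemize}

\begin{theorem}\label{ThmA}
There exist $C,\delta>0$, depending only on $G$, $\Gamma$ and $\kappa_0$, such that every $\nu$ satisfying \eqref{INV} and \eqref{ND} also satisfies
\[
|\nu(\phi)-\mu(\phi)|\le C\,\|\phi\|_\Lip\,e^{-\delta\Lambda}
\]
for all bounded Lipschitz functions $\phi$.
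\end{theorem}

Next, fix a compact set $\Omega\subset X$ and a non-negative $\chi\in C_c^\infty(U)$ with integral one. Theorem \ref{ThmA} will yield $\delta_0=\delta_0(G,\Gamma,U)>0$ and $C_0=C_0(\chi,\Omega)$ such that
\begin{equation}\tag{EQ1}\label{EQ1}
\Big|\int_U\chi(u)\phi(g_tux)\,du-\mu(\phi)\Big|\le C_0\,\|\phi\|_\Lip\,e^{-\delta_0\lfloor t\rfloor}
\end{equation}
for all $t\in\fa_U^+$, $x\in\Omega$ and bounded Lipschitz $\phi$.

\begin{theorem}\label{ThmB}
Assume \eqref{EQ1}. There exist $\delta>0$, depending only on $G,\Gamma,U,\delta_0$, and $C>0$ such that
\begin{multline*}
\Big|\int_U\chi(u)h(u)\prod_{i=1}^r\phi_i(g_{t_i}ux_i)\,du-\int_U\chi h\,du\cdot\prod_{i=1}^r\mu(\phi_i)\Big|\\
\le C\,r\,\|h\|_W\,S(\phi_1,\ldots,\phi_r)\,e^{-\delta\Delta_r(t_1,\ldots,t_r)}
\end{multline*}
for all $r\ge1$, $h\in W(U)$, $t_i\in\fa_U^+$, $x_i\in\Omega$ and bounded Lipschitz $\phi_i$.
\end{theorem}

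Theorem \ref{th:general} follows by taking $\chi$ constant and positive on $Q$, and $h$ a multiple of $f$.

If $Y=Ux$ is compact, choose $\chi$ so that its right translates by the stabilizer of $x$ in $U$ have constant sum. Then $\chi\,du$ projects to the invariant probability measure on $Y$. If moreover $U$ is abelian, the density of a Wiener measure $\sigma$ lifts to an absolutely convergent sum $h$ of characters of $U$, with $\|h\|_W\le\|\sigma\|_W$. This gives Theorem \ref{th:special}, in which $\min_it_i$ is comparable to the distance to the boundary of the cone. It also gives the analogue of Theorem \ref{th:special} for every abelian $U$.

\section{Notations}\label{sec:notation}

\subsection{Norms}
Put $N:=\dim G$ and $d_\gamma:=\dim\fg_\gamma$. We fix a Euclidean norm on $\fg$ for which the spaces $\fg_\gamma$ are orthogonal. It defines a right-invariant Riemannian metric on $G$, and hence a metric on $X$. Let $\bB_\rho\subset\fg$ be the closed ball of radius $\rho$ about $0$. We have
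\begin{equation}\label{eq:lip}
|\phi(\exp(w)x)-\phi(x)|\le\|w\|\,\|\phi\|_\Lip,\qquad\|\phi\circ g\|_\Lip\le\|\Ad g\|\,\|\phi\|_\Lip,
\end{equation}
and $\|\Ad\exp w\|\ll\max(1,\|w\|)^N$ for root vectors $w$. Implied constants may depend on $G,\Gamma,U$ and, when these are present, on $\kappa_0,\chi,\Omega,C_0$. They never depend on $r$, the translations or the test functions.

For a compact convex symmetric neighbourhood $B$ of $0$ in $\fg$, a measure $\nu$ and $x\in X$, we write
\[
\nu_x(B):=\nu(\exp(B)x),\qquad D_x(B):=\nu_x(B)/\vol(B).
\]

\subsection{Mixing and non-divergence}
We use two known results. The first is exponential mixing (see \cite[2.4.3--2.4.4]{KM1}, and \cite{KM3,KS} for the spectral gap). There are $c'>0$ and $d\ge1$ such that
\[
\big|\mu(\phi\circ g\cdot\overline\psi)-\mu(\phi)\overline{\mu(\psi)}\big|\ll\|\Ad g\|^{-c'}\,\|\phi\|_{L^2_d}\|\psi\|_{L^2_d}
\]
for $g\in G$ and smooth vectors $\phi,\psi\in L^2(\mu)$, where $\|\cdot\|_{L^2_d}$ is the Sobolev norm of order $d$.

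Convolution on $G$ at scale $\eps$ changes a bounded Lipschitz function $\phi$ by at most $\eps\|\phi\|_\Lip$, and produces a smooth vector of Sobolev norm $O(\eps^{-d}\|\phi\|_\infty)$. So the same estimate holds with Lipschitz norms and the exponent $c:=\min(1/2,c'/(2d+1))$. For unit root vectors $w$ we have $\|\Ad\exp(\tau w)\|\gg|\tau|$. Hence, if $\mu(\phi)=0$ and $R\ge1$,
\begin{equation}\tag{EQ2}\label{EQ2}
\frac1{R^2}\int_0^R\!\!\int_0^R\big|\mu\big(\phi\circ\exp(\tau w)\cdot\overline{\phi\circ\exp(\tau'w)}\big)\big|\,d\tau\,d\tau'\ll R^{-c}\,\|\phi\|_\Lip^2 .
\end{equation}

The second result is the non-divergence theorem of Shi \cite[Theorem 1.3]{Shi}. There is $\kappa_0=\kappa_0(G,\Gamma,U)>0$ such that, for compact $Q\subset U$ and $\Omega\subset X$, the Haar measure on $U$ satisfies
\begin{equation}\label{eq:shi}
\big|\{u\in Q:\ g_tux\notin X_\eps\}\big|\ll_{Q,\Omega}\eps^{\kappa_0}\qquad\text{for all }t\in\fa_U^+,\ x\in\Omega,\ \eps>0.
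\end{equation}

\subsection{Roots}
The following two lemmas are proved in Section \ref{sec:roots}.

\begin{lemma}\label{lem:gen}
There is $c_1\in(0,1]$ such that, for every $t\in\fa_U^+$, the set
\[
V(t):=\{\alpha\in\Phi(\fu):\ \alpha(t)\ge c_1\lfloor t\rfloor\}
\]
is generating. In particular, it spans $\fa^*$.
\end{lemma}

Let $V$ be a generating set. We say that $\beta\in\Phi_0$ is \emph{dominated} by a tuple of roots $(\gamma_1,\ldots,\gamma_q)$, with $q\le N$, if there are $\alpha_i\in V$, unit vectors $w_i\in\fg_{\alpha_i}$ and integers $k_i\ge1$ such that
\begin{equation}\label{eq:dom}
\beta=\gamma_i+k_i\alpha_i\ \text{ for all }i,\qquad\text{and}\qquad\fg_\beta=\sum\nolimits_{i=1}^q(\ad w_i)^{k_i}\fg_{\gamma_i}.
\end{equation}
There are finitely many such relations, and we fix $\alpha_i,w_i,k_i$ for each of them.

\begin{lemma}\label{lem:dom}
Let $V$ be generating.
\begin{itemize}
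\item[(i)] If $\alpha\in V$, $\gamma\in\Phi$ and $\gamma(\alpha^\vee)<0$, then $\rs_\alpha\gamma$ is dominated by $\gamma$.
\item[(ii)] The weight $0$ is dominated by some tuple of roots.
\end{itemize}
\end{lemma}

\section{Proof of the main theorems}

Steps I--III prove Theorem \ref{ThmB}. Step IV reduces Theorem \ref{ThmA} to a dimension estimate, and Step V verifies \eqref{EQ1}.

\subsection{Step I: thin sets of indices (base of induction)}
Fix $r$, the $t_i$ and the $x_i$, and write $\Delta:=\Delta_r(t_1,\ldots,t_r)$. We may assume that $\Delta>0$. Let $k_0:=\dim\fa$. Choose $\eps_0>0$ such that $\max_l|\alpha_l(s)|\ge2\eps_0\|s\|$ for all $s\in\fa$ and all bases $\alpha_1,\ldots,\alpha_{k_0}$ of $\fa^*$ consisting of roots.

A set $I\subset\{1,\ldots,r\}$ is \emph{$k$-thin} if there are $k$ linearly independent roots $\alpha\in\Phi(\fu)$, each of which satisfies
\[
|\alpha(t_i)-\alpha(t_j)|\le\eps_0\Delta\qquad\text{for all }i,j\in I.
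\]
Every set is $0$-thin, and subsets of $k$-thin sets are $k$-thin. A $k_0$-thin set has at most one element.

For $K\ge1$, let $E_k(K)$ be the supremum of
\[
\Big|\int_U\chi(u)h(u)\prod_{i\in I}\phi_i(g_{t_i}ux_i)\,du-\int_U\chi h\,du\cdot\prod_{i\in I}\mu(\phi_i)\Big|
\]
over all $k$-thin sets $I$, all $\phi_i$ with $\|\phi_i\|_\infty\le1$ and $\|\phi_i\|_\Lip\le K$, and all $h(u)=\langle\pi(u)\xi,\zeta\rangle$ with unit vectors $\xi,\zeta$. Let $E_k'(K)$ be the same supremum restricted to $h=1$. Then $E_k'(K)\le E_k(K)\le2$, and \eqref{EQ1} gives
\begin{equation}\label{eq:base}
E_{k_0}'(K)\ll Ke^{-\delta_0\Delta}.
\end{equation}

\subsection{Step II: a recursive estimate (inductive step)}
Put $\eps_1:=\frac12\min(\eps_0,c_1)$.

\begin{proposition}\label{prop:rec}
There is $C_1\ge1$ such that for $0\le k<k_0$, $K\ge1$ and $1\le R\le e^{\eps_1\Delta}$,
\[
E_k(K)\ll r^2KR^{-c/2}+r\,E_{k+1}'(C_1R^NK)^{1/2}.
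\]
\end{proposition}

\begin{proof}
Let $I\ne\emptyset$, $\phi_i$ and $h$ be as in the definition of $E_k(K)$, and pick $i_0\in I$. By Lemma \ref{lem:gen}, some $\alpha\in V(t_{i_0})$ is linearly independent of the $k$ roots which make $I$ thin. Let $j\in I$ maximize $\alpha(t_j)$. Then $\alpha(t_j)\ge c_1\Delta\ge2\log R$, and the set
\[
J:=\{i\in I:\ \alpha(t_i)\ge\alpha(t_j)-2\log R\}
\]
is $(k+1)$-thin. Put $\psi_j:=\frac12(\phi_j-\mu(\phi_j))$ and $\psi_i:=\phi_i$ for $i\ne j$. These functions obey the same bounds as the $\phi_i$. For $I'\subset I$, let $F_{I'}(u):=\prod_{i\in I'}\psi_i(g_{t_i}ux_i)$. We claim that
\begin{equation}\label{eq:claim}
\Big|\int_U\chi hF_I\,du\Big|\ll rKR^{-c/2}+E_{k+1}'(C_1R^NK)^{1/2}.
\end{equation}
The left-hand side is half the error made by replacing $\phi_j$ with the constant $\mu(\phi_j)$. Since $I\setminus\{j\}$ is again $k$-thin, at most $r$ applications of \eqref{eq:claim} prove the proposition.

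Fix a unit vector $w\in\fg_\alpha$, and put $v_\tau:=\exp(\tau e^{-\alpha(t_j)}w)$ for $0\le\tau\le R$. Then
\[
g_{t_i}v_\tau=\exp(\tau\lambda_iw)g_{t_i},\qquad\lambda_i:=e^{\alpha(t_i)-\alpha(t_j)}\le1.
\]
Here $\lambda_j=1$, and $\lambda_i\le R^{-2}$ for $i\in I\setminus J$. Also, $v_\tau$ is within distance $R^{-1}$ of the identity. Hence
\[
\int_U|\chi(v_\tau u)-\chi(u)|\,du\ll R^{-1},\qquad|F_{I\setminus J}(v_\tau u)-F_{I\setminus J}(u)|\le rKR^{-1}.
\]
Substituting $u\mapsto v_\tau u$ and averaging over $\tau$, we obtain
\begin{equation}\label{eq:avg}
\Big|\int_U\chi hF_I\,du\Big|\le\int_U\chi(u)\Big|\frac1R\int_0^Rh(v_\tau u)F_J(v_\tau u)\,d\tau\Big|\,du+O(rKR^{-1}).
\end{equation}
Since $h(v_\tau u)=\langle\pi(u)\xi,\pi(v_\tau)^{-1}\zeta\rangle$, the inner average has modulus at most
\[
\Big\|\frac1R\int_0^R\overline{F_J(v_\tau u)}\,\pi(v_\tau)^{-1}\zeta\,d\tau\Big\|.
\]
We apply the Cauchy--Schwarz inequality to the probability measure $\chi\,du$ and expand the square of this norm. The coefficients $\langle\pi(v_\tau)^{-1}\zeta,\pi(v_{\tau'})^{-1}\zeta\rangle$ do not depend on $u$ and have modulus at most one. So the square of the integral on the right of \eqref{eq:avg} is at most
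\[
\frac1{R^2}\int_0^R\!\!\int_0^R\Big|\int_U\chi(u)\prod_{i\in J}\psi_{i,\tau,\tau'}(g_{t_i}ux_i)\,du\Big|\,d\tau\,d\tau',
\]
where
\[
\psi_{i,\tau,\tau'}:=\psi_i\circ\exp(\tau\lambda_iw)\cdot\overline{\psi_i\circ\exp(\tau'\lambda_iw)}.
\]
These functions are bounded by one, and by \eqref{eq:lip} their Lipschitz norms are at most $C_1R^NK$. Hence the integral over $U$ has modulus at most
\[
E_{k+1}'(C_1R^NK)+|\mu(\psi_{j,\tau,\tau'})|.
\]
By \eqref{EQ2}, the last term has average $O(K^2R^{-c})$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Step III: induction on the rank}
Put $\delta^{(k_0)}:=\delta_0$. Suppose that $k<k_0$ and that $E'_{k+1}(K)\ll rKe^{-\delta^{(k+1)}\Delta}$ for all $K\ge1$. For $k=k_0-1$ this holds by \eqref{eq:base}. Apply Proposition \ref{prop:rec} with
\[
R=e^{\eta\Delta},\qquad\eta:=\min\big(\eps_1,\ \delta^{(k+1)}/(N+1)\big).
\]
It gives $E_k(K)\ll r^2Ke^{-c\eta\Delta/2}$. Taking the geometric mean with the bound $E_k(K)\le2$, we get
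\[
E_k'(K)\le E_k(K)\ll rKe^{-\delta^{(k)}\Delta},\qquad\delta^{(k)}:=c\eta/4.
\]
After $k_0$ steps we reach $E_0(K)\ll rKe^{-\delta^{(0)}\Delta}$. Normalize $\|\phi_i\|_\infty=1$ and take $K=S(\phi_1,\ldots,\phi_r)$. This proves Theorem \ref{ThmB}.\qed

\subsection{Step IV: from large dimension to equidistribution}
The proof of the next proposition is given in Section \ref{sec:dim}.

\begin{proposition}\label{prop:dim}
For all $\kappa_0,\eps>0$ there exist $\kappa,\Lambda_0>0$ such that, if $\Lambda\ge\Lambda_0$ and $\nu$ satisfies \eqref{INV} and \eqref{ND}, then
\[
\nu\big\{x:\ D_x(\bB_{e^{-\Lambda}})>e^{\eps\Lambda}\big\}\le e^{-\kappa\Lambda}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThmA}]
We may assume that $\Lambda$ is large, $\mu(\phi)=0$ and $\|\phi\|_\Lip\le1$. Put $\rho:=e^{-\Lambda}$ and $R:=\rho^{-1/(2N)}$. Fix $\alpha\in V$ and a unit vector $w\in\fg_\alpha$, and let
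\[
\Psi:=\frac1R\int_0^R\phi\circ\exp(\tau w)\,d\tau.
\]
By \eqref{INV}, \eqref{eq:lip} and \eqref{EQ2},
\[
|\nu(\phi)-\nu(\Psi)|\le\rho,\qquad\|\Psi\|_\Lip\ll\rho^{-1/2},\qquad\mu(|\Psi|)\ll\rho^{c/(4N)}.
\]
Let $\eps:=c/(8N)$, and let $Z$ be the set of $x\in X_{\sqrt\rho}$ with $D_x(\bB_\rho)\le\rho^{-\eps}$. By Proposition \ref{prop:dim} and \eqref{ND}, we have $\nu(X\setminus Z)\le\rho^\kappa+\Lambda\rho^{\kappa_0/2}$. For $x\in Z$,
\[
|\Psi(x)|\ll\rho^{1/2}+\rho^{-N}\int_{\exp(\bB_{\rho/3})x}|\Psi|\,d\mu.
\]
If $\exp(\bB_{\rho/3})y$ contains a point $x_0\in Z$, then it lies in $\exp(\bB_\rho)x_0$, so its $\nu$-measure is $O(\rho^{N-\eps})$. Integrating over $Z$ and using Fubini's theorem, we find
\[
\int_Z|\Psi|\,d\nu\ll\rho^{1/2}+\rho^{-\eps}\mu(|\Psi|)\ll\rho^{c/(8N)}.
\]
Since $|\Psi|\le1$, the theorem follows.
\end{proof}

\subsection{Step V: verification of \eqref{EQ1}}
Let $\nu$ be the image of $\chi\,du$ under $u\mapsto g_tux$. Take $V:=V(t)$, $\Lambda:=c_1\lfloor t\rfloor/(3L)$, and $\kappa_0$ as in \eqref{eq:shi}. We may assume that $\Lambda$ is large in terms of $\chi$ and $\Omega$.

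Let $\alpha\in V$ and $w\in\fg_\alpha$ with $\|w\|\le e^{L\Lambda}$. Then $\exp(w)g_t=g_t\exp(w')$, where $w'=e^{-\alpha(t)}w$ is a vector in the Lie algebra of $U$ of norm at most $e^{-2L\Lambda}$. Hence $\|\exp(w)_*\nu-\nu\|\ll e^{-2L\Lambda}$, which gives \eqref{INV}. If $\|s\|\le L\Lambda$, then $t+s\in\fa_U^+$, so \eqref{eq:shi} gives \eqref{ND}. Now Theorem \ref{ThmA} yields \eqref{EQ1}, with an exponent independent of $\chi$ and $\Omega$.\qed

\section{Proof of Lemmas \ref{lem:gen} and \ref{lem:dom}}\label{sec:roots}

\begin{proof}[Proof of Lemma \ref{lem:gen}]
Fix $z\in\fa$ such that $\alpha(z)\ge1$ for $\alpha\in\Phi(\fu)$, and $\alpha(z)=0$ for the roots of the Levi factor of $P$. Put $c_1:=\min(1,1/(4\|z\|))$. The point $t-2c_1\lfloor t\rfloor z$ lies in the open cone $\fa_U^+$. Perturbing it, we find a regular element $t^0\in\fa_U^+$ with
\[
\alpha(t^0)<\alpha(t)-c_1\lfloor t\rfloor\qquad\text{for all }\alpha\in\Phi(\fu).
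\]
Let $\Phi^+$ be the system of roots positive on $z-\eta t^0$, for small $\eta>0$. It consists of $\Phi(\fu)$ and of the Levi roots which are negative on $t^0$. Therefore
\[
V_0:=\{\alpha\in\Phi^+:\ \alpha(t^0)>0\}\subset V(t).
\]
Every fundamental weight $\varpi$ of $\Phi^+$ is non-negative on the open cone $\fa_U^+$, so $\varpi(t^0)>0$.

We define $t^j$ recursively. If some simple root $\alpha_j$ is positive on $t^{j-1}$, put
\[
t^j:=\rs_{\alpha_j}t^{j-1},\qquad V_j:=\{\alpha\in\Phi^+:\ \alpha(t^j)>0\}.
\]
The reflection $\rs_{\alpha_j}$ permutes the positive roots not proportional to $\alpha_j$. Hence $V_j\subset\rs_{\alpha_j}(V_{j-1}\setminus\{\alpha_j\})$, and the process stops at an antidominant element $t^q$.

Let $\mathcal W$ be the group generated by the reflections in the roots of $V(t)$. By induction on $j$, we have $\rs_{\alpha_j}\in\mathcal W$ and $V_j\subset\mathcal W\,V(t)$. In particular, $\mathcal W\,V(t)$ contains $\alpha_j$, and also $2\alpha_j$ if this is a root.

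Suppose that some simple root does not occur among the $\alpha_j$. Its fundamental weight $\varpi$ is then fixed by every $\rs_{\alpha_j}$, so $\varpi(t^q)=\varpi(t^0)>0$. This is impossible, because $\varpi$ is a non-negative combination of simple roots and $t^q$ is antidominant. So $\mathcal W$ is the whole Weyl group, and $\mathcal W\,V(t)=\Phi$. Finally, $\mathcal W$ preserves the span of $V(t)$, so this span is $\fa^*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dom}]
Every non-zero $w\in\fg_\alpha$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $\alpha^\vee$ and third element in $\fg_{-\alpha}$ (see \cite[Proposition 6.52]{Kn}). Let $k:=-\gamma(\alpha^\vee)>0$. The representation theory of $\mathfrak{sl}_2$, applied to $\bigoplus_{j\in\bZ}\fg_{\gamma+j\alpha}$, shows that
\begin{equation}\label{eq:sl2}
(\ad w)^k\fg_\gamma=\fg_{\gamma+k\alpha}=\fg_{\rs_\alpha\gamma}.
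\end{equation}
This proves (i).

For (ii) it suffices to show that $\fg_0=\sum_{\alpha\in V}[\fg_\alpha,\fg_{-\alpha}]$. Indeed, we may then let the $w_i$ run through bases of the spaces $\fg_\alpha$ with $\alpha\in V$. The Killing form is non-degenerate on $\fg_0$. Let $y\in\fg_0$ be orthogonal to the sum. The form is invariant and pairs $\fg_\alpha$ non-degenerately with $\fg_{-\alpha}$, so $y$ centralizes $\fg_{\pm\alpha}$ for all $\alpha\in V$. By \eqref{eq:sl2}, applied to $\alpha$ and to $-\alpha$, the set of roots $\gamma$ with $[y,\fg_\gamma]=0$ is invariant under $\rs_\alpha$ for $\alpha\in V$. It contains $V$, so it equals $\Phi$. The root spaces generate $\fg$, since $G$ has no compact factors. Hence $y=0$.
\end{proof}

\section{Proof of Proposition \ref{prop:dim}}\label{sec:dim}

\subsection{Densities on boxes}
For $\ell\in\bR^{\Phi_0}$, define the box
\[
B(\ell):=\Big\{\sum\nolimits_{\gamma\in\Phi_0}y_\gamma:\ y_\gamma\in\fg_\gamma,\ \|y_\gamma\|\le e^{\Lambda\ell_\gamma}\Big\},
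\]
and put
\[
\Theta_{\nu,x}(\ell):=\Lambda^{-1}\log D_x(B(\ell)).
\]
Let $\be_\gamma$ be the standard basis of $\bR^{\Phi_0}$, and let $\one:=\sum_\gamma\be_\gamma$. For $s\in\fa$, let $\hat s:=(\gamma(s))_{\gamma\in\Phi_0}$, so that $\Ad(g_{\Lambda s})B(\ell)=B(\ell+\hat s)$. We write $\ell\wedge\ell'$ and $\ell\vee\ell'$ for the coordinatewise minimum and maximum. Set
\[
L_0:=1+2N\sum_{\alpha\in\Phi}\|\alpha^\vee\|,\qquad L:=3N+1+L_0\big(1+\max_{\alpha\in\Phi}\|\alpha\|\big).
\]
A point
\[
p=\hat s-\lambda\one,\qquad\|s\|<L_0,\quad0<\lambda<2,
\]
is called \emph{central}. Its box is conjugate to an approximate ball of radius $e^{-\lambda\Lambda}$. The central points form an open subset of the subspace $\mathcal E:=\bR\one\oplus\hat\fa$. We put $\mathcal Q(p):=\{\ell:\|\ell-p\|_\infty<\lambda/10\}$.

Given a central point $p$, points $\ell,\ell'\in\mathcal Q(p)$ and a number $0<T<\lambda/10$, consider the following inequalities for a function $\Theta$:
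\begin{itemize}
\item[(F1)] $\Theta(\ell)\ge0$ and $\Theta(p)\le N\lambda$.
\item[(F2)] $0\le\Theta(\ell)-\Theta(\ell')\le N\|\ell-\ell'\|_\infty$, if $\ell\le\ell'$ coordinatewise.
\item[(F3)] $\Theta(\ell)+\Theta(\ell')\le\Theta(\ell\wedge\ell')+\Theta(\ell\vee\ell')$.
\item[(F4)] $\Theta(p)\le\Theta(p+T\be_\alpha)$ for all $\alpha\in V$.
\item[(F5)] Whenever $\beta$ is dominated by $(\gamma_1,\ldots,\gamma_q)$,
\[
\Theta(p+T\one-T\be_\beta)+\sum_{i=1}^q\Theta(p+T\be_{\gamma_i})\le q\,\Theta(p)+\Theta(p+T\one).
\]
\end{itemize}
The next lemma is proved in Section \ref{sec:local}.

\begin{lemma}\label{lem:F}
Fix $p,\ell,\ell',T$ as above and $\kappa_0,\eps'>0$. There is $\kappa'>0$ such that the following holds for all large $\Lambda$ and all $\nu$ satisfying \eqref{INV} and \eqref{ND}. For all $x$ outside a set of $\nu$-measure at most $e^{-\kappa'\Lambda}$, the function $\Theta_{\nu,x}$ satisfies \textup{(F1)--(F5)} with an additive error of at most $\eps'$ in each inequality.
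\end{lemma}

\subsection{Passing to a limit}
Suppose that Proposition \ref{prop:dim} fails for some $\kappa_0$ and $\eps$. Then there are $\Lambda_n\ge n$ and measures $\nu_n$ satisfying \eqref{INV} and \eqref{ND} such that the sets
\[
Z_n:=\big\{x:\ D_x(\bB_{e^{-\Lambda_n}})>e^{\eps\Lambda_n}\big\}
\]
have $\nu_n(Z_n)>e^{-\Lambda_n/n}$. Passing to a subsequence, we may assume that $V$ is fixed.

Consider the countably many instances of Lemma \ref{lem:F} in which $p,\ell,\ell',T,\eps'$ are rational. Rational points are dense among the central points, because the roots take integer values on the coroots. The exceptional sets of finitely many instances cannot cover $Z_n$ when $n$ is large. By a diagonal argument, we may choose $x_n\in Z_n$ such that each instance holds at $x_n$ for all large $n$.

Let $\mathcal U:=\bigcup_p\mathcal Q(p)$, where $p$ runs over the central points. At each rational point of $\mathcal U$, the sequence $\Theta_{\nu_n,x_n}$ is bounded for large $n$: below by (F1), and above because $\nu_n(X)=1$. Along a subsequence it converges at all these points. By (F2), the limit is locally Lipschitz, so it extends to a locally Lipschitz function $\Theta$ on $\mathcal U$. By continuity, $\Theta$ satisfies (F1)--(F5) exactly, for all admissible real parameters.

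The box $B(-\one)$ contains $\bB_{e^{-\Lambda}}$ and has comparable volume. Therefore
\begin{equation}\label{eq:contra}
\Theta(-\one)\ge\eps.
\end{equation}
We shall contradict \eqref{eq:contra}. Put $s_0:=\sum_{\alpha\in V}\alpha^\vee$, fix $0<\lambda_0<1$, and consider the segment
\[
p(\tau):=-\one+\tau(\one+2N\hat s_0),\qquad0\le\tau\le1-\lambda_0.
\]
It consists of central points, and $p(\tau)$ has $\lambda=1-\tau$. We claim that
\begin{equation}\label{eq:mono}
\Theta(p(0))\le\Theta(p(1-\lambda_0)).
\end{equation}
Together with (F1), this gives $\Theta(-\one)\le N\lambda_0$, which contradicts \eqref{eq:contra} for small $\lambda_0$. It remains to prove \eqref{eq:mono}.

\subsection{Smoothing}
Let $\vartheta$ be a smooth probability density on $\mathcal E$ with small support about $0$, and put
\[
\Theta_*(\ell):=\int_{\mathcal E}\Theta(\ell-\xi)\vartheta(\xi)\,d\xi.
\]
This function is defined near the segment, and there it satisfies (F2) and (F3) locally. Since we average only along $\mathcal E$, it also satisfies (F4) and (F5) at the points of the segment, for small $T$. It suffices to prove \eqref{eq:mono} for $\Theta_*$, because $\Theta_*\to\Theta$ as the support of $\vartheta$ shrinks.

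We first show that $\Theta_*$ is continuously differentiable in all the variables. Convolve it with a smooth approximate identity on $\bR^{\Phi_0}$, and let $H$ be the Hessian of the result. By (F3), we have $H_{\gamma\gamma'}\ge0$ for $\gamma\ne\gamma'$. For fixed $\xi\in\mathcal E$, the vector $H\xi$ is bounded independently of the approximate identity. Indeed, the derivative along $\xi$ can be put on $\vartheta$, and $\Theta$ is Lipschitz near the segment.

Choose $\xi\in\hat\fa$ with pairwise distinct coordinates. Then
\[
\sum_{\gamma\ne\gamma'}H_{\gamma\gamma'}(\xi_\gamma-\xi_{\gamma'})^2=2\sum_\gamma\xi_\gamma^2\,(H\one)_\gamma-2\langle H\xi,\xi\rangle.
\]
The right-hand side is bounded, and the terms on the left are non-negative. So the off-diagonal entries of $H$ are bounded. The diagonal entries are then bounded too, because $H\one$ is. By the Arzel\`a--Ascoli theorem, $\Theta_*$ is of class $C^1$ near the segment.

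\subsection{Monotonicity along the segment}
Fix a point $p$ of the segment, and put
\[
\omega_\gamma:=-\partial_\gamma\Theta_*(p),\qquad\omega_{\max}:=\max_{\gamma\in\Phi}\omega_\gamma.
\]
By (F2), we have $\omega_\gamma\ge0$. By (F4), we have $\omega_\alpha=0$ for $\alpha\in V$. Expanding (F5) to first order in $T$ gives $\omega_\beta\le\sum_i\omega_{\gamma_i}$. By Lemma \ref{lem:dom}, this implies
\begin{equation}\label{eq:omega}
\omega_{\rs_\alpha\gamma}\le\omega_\gamma\ \text{ if }\alpha\in V\text{ and }\gamma(\alpha^\vee)<0,\qquad\text{and}\qquad\omega_0\le N\omega_{\max}.
\end{equation}
Pairing $\gamma$ with $\rs_\alpha\gamma$, we compute
\[
\partial_{\hat s_0}\Theta_*(p)=-\sum_{\alpha\in V}\sum_{\gamma\in\Phi}\gamma(\alpha^\vee)\,\omega_\gamma=\sum_{\alpha\in V}\ \sum_{\gamma:\,\gamma(\alpha^\vee)<0}|\gamma(\alpha^\vee)|\,(\omega_\gamma-\omega_{\rs_\alpha\gamma}).
\]
By \eqref{eq:omega}, each term on the right is at least $|\omega_\gamma-\omega_{\rs_\alpha\gamma}|$. Since $V$ is generating, any root is joined to an element of $V$ by a chain of distinct roots, in which each step is a reflection in a root of $V$. As $\omega$ vanishes on $V$, the triangle inequality gives
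\[
\partial_{\hat s_0}\Theta_*(p)\ge\omega_{\max}.
\]
On the other hand, by \eqref{eq:omega},
\[
-\partial_\one\Theta_*(p)=\sum_{\gamma\in\Phi_0}\omega_\gamma\le(|\Phi|+N)\,\omega_{\max}\le2N\omega_{\max}.
\]
So the derivative of $\Theta_*$ in the direction $\one+2N\hat s_0$ is non-negative along the segment. This proves \eqref{eq:mono}, and with it Proposition \ref{prop:dim}.\qed

\section{Proof of Lemma \ref{lem:F}}\label{sec:local}

\subsection{Inequalities for an arbitrary measure}
A \emph{$\rho$-body} is a compact convex symmetric set $B$ with $\bB_{\rho^{5/4}}\subset B\subset\bB_{\rho^{3/4}}$. Throughout this section $\rho$ is small. If $y$ and $y'$ have norm $O(\rho^{3/4})$, then
\begin{equation}\label{eq:bch}
\exp(y)\exp(y')=\exp(y+y'+y'')\qquad\text{with }\|y''\|\ll\rho^{3/2}.
\end{equation}
In particular, $y''\in\frac1{10}B$ for every $\rho$-body $B$.

\begin{lemma}\label{lem:local}
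Let $\nu$ be a Borel probability measure on $X$, let $B,B'$ be $\rho$-bodies, and let $M\ge1$. All $x\in X_{\sqrt\rho}$ outside a set of $\nu$-measure $O(1/M)$ satisfy:
\begin{itemize}
\item[(i)] $D_x(B)\ge M^{-1}$;
\item[(ii)] $D_x(B')\le M\,D_x(B)$, if $B\subset B'$;
\item[(iii)] $D_x(B)\,D_x(B')\le M^2\,D_x(B\cap B')\,D_x(B+B')$.
\end{itemize}
\end{lemma}

\begin{proof}
All the denominators below are positive on the support of $\nu$. We use repeatedly that $y\in\exp(B)x$ if and only if $x\in\exp(B)y$.

Let $B\subset B'$, where for the moment these sets may be bounded dilates of $\rho$-bodies. Cover $B'$ by $O(\vol B'/\vol B)$ translates $b+\frac14B$ with $b\in B'$. Let $y\in X$ and $Z:=\exp(b+\frac14B)y$. By \eqref{eq:bch}, we have $Z\subset\exp(B)x$ for every $x\in Z$, so $\int_Z\nu_x(B)^{-1}d\nu(x)\le1$. Summing over $b$ gives
\begin{equation}\label{eq:cover}
\int_{\exp(B')y}\frac{d\nu(x)}{\nu_x(B)}\ll\frac{\vol B'}{\vol B}\qquad\text{for all }y\in X.
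\end{equation}
Integrating \eqref{eq:cover} against $d\nu(y)$, we get $\int D_x(B')D_x(B)^{-1}d\nu(x)\ll1$. Markov's inequality now gives (ii).

For (i), take $B'=B$ and integrate \eqref{eq:cover} against $d\mu(y)$. Since $\mu(\exp(B)x)\gg\vol B$ for $x\in X_{\sqrt\rho}$, we get $\int_{X_{\sqrt\rho}}D_x(B)^{-1}d\nu(x)\ll1$, and (i) follows.

For (iii), let $B,B'$ be arbitrary $\rho$-bodies. Put $\Sigma:=B+B'$ and
\[
Z(y,y'):=X_{\sqrt\rho}\cap\exp(B)y\cap\exp(B')y'.
\]
By Fubini's theorem,
\[
\int_{X_{\sqrt\rho}}\frac{\nu_x(B)\,\nu_x(B')}{\nu_x(B\cap B')\,\nu_x(4\Sigma)}\,d\nu(x)=\iint\int_{Z(y,y')}\frac{d\nu(x)}{\nu_x(B\cap B')\,\nu_x(4\Sigma)}\,d\nu(y')\,d\nu(y).
\]
Suppose that $Z(y,y')$ contains a point $x_0$. By \eqref{eq:bch}, we have $y'\in\exp(2\Sigma)y$, and $\nu_x(4\Sigma)\ge\nu_y(2\Sigma)$ for all $x\in Z(y,y')$. By \eqref{eq:bch} and injectivity at $x_0$,
\[
Z(y,y')\subset\exp(3B)x_0\cap\exp(3B')x_0=\exp\big(3(B\cap B')\big)x_0.
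\]
Hence, by \eqref{eq:cover}, the innermost integral is $O(1/\nu_y(2\Sigma))$. It vanishes unless $y'\in\exp(2\Sigma)y$, so the whole expression is $O(1)$.

By Markov's inequality, and by (ii) applied to $\Sigma\subset4\Sigma$, we have
\[
\nu_x(B)\,\nu_x(B')\le M^2\,\nu_x(B\cap B')\,\nu_x(\Sigma)
\]
for $x\in X_{\sqrt\rho}$ outside a set of measure $O(1/M)$. Finally,
\[
\vol(B\cap B')\vol(B+B')\ll\vol(B)\vol(B').
\]
Indeed, John's theorem reduces this to two ellipsoids, which are diagonal in a common basis. Replacing $M$ by a constant multiple, we obtain (iii).
\end{proof}

\subsection{Reduction to $s=0$}
Let $p=\hat s-\lambda\one$, and put $\nu':=(g_{-\Lambda s})_*\nu$ and $x':=g_{-\Lambda s}x$. Since $\Ad(g_{\Lambda s})$ preserves volume,
\[
\Theta_{\nu,x}(\ell+\hat s)=\Theta_{\nu',x'}(\ell).
\]
Put $\rho:=e^{-\lambda\Lambda}$. By the choice of $L$, the measure $\nu'$ satisfies \eqref{INV} for $\|w\|\le e^\Lambda$, and $\nu'(X\setminus X_{\sqrt\rho})\le\Lambda\rho^{\kappa_0/2}$. We use only these two properties. So we may assume that $s=0$ and $x\in X_{\sqrt\rho}$.

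Let $M:=\lceil e^{\eta\Lambda}\rceil$, where $\eta>0$ is small in terms of $\lambda$ and $\eps'$. Below, $C$ denotes constants depending only on $G$. For large $\Lambda$, every body that occurs contains $\bB_{M^{-C}\rho^{11/10}}$ and lies in $\bB_{M^C\rho^{9/10}}$, so it is a $\rho$-body.

We shall discard finitely many sets of measure $O(1/M)$, and prove multiplicative forms of (F1)--(F5) up to factors $M^C$. This suffices when $\eta$ is small. By Lemma \ref{lem:local}(i), we may assume that each of the finitely many boxes $B$ in (F1)--(F5) satisfies
\begin{equation}\label{eq:floor}
\nu_x(B)\ge e^{-3N\Lambda}\ge2e^{-L\Lambda}.
\end{equation}

\subsection{The inequalities (F1)--(F4)}
The lower bounds in (F1) and (F2) follow from Lemma \ref{lem:local}(i) and (ii). The upper bounds hold because $\nu_x(B)$ is at most one and increases with $B$. We have
\[
B(\ell)\cap B(\ell')=B(\ell\wedge\ell'),\qquad B(\ell)+B(\ell')\supset B(\ell\vee\ell'),
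\]
so (F3) follows from Lemma \ref{lem:local}(iii) and (ii).

For (F4), let $B:=B(p)$ and $B':=B(p+T\be_\alpha)$. Choose a $5\rho$-separated set of $\gg e^{d_\alpha T\Lambda}$ vectors $w\in\fg_\alpha\cap B'$. By \eqref{eq:bch}, we have $\exp(w)\exp(B)\subset\exp(w+2B)$. The sets $w+2B$ are disjoint and lie in $3B'$. So the sets $\exp(w)\exp(B)x$ are disjoint subsets of $\exp(3B')x$. By \eqref{INV} and \eqref{eq:floor}, each has measure at least $\nu_x(B)/2$. Thus $D_x(B)\ll D_x(3B')$, and Lemma \ref{lem:local}(ii) gives (F4).

\subsection{The inequality (F5)}
Let $w_i$ and $k_i$ be as in \eqref{eq:dom}. Put $v_i:=\exp(w_i)$ and $B_i:=B(p+T\be_{\gamma_i})$, and consider
\[
Z_i:=\big\{x:\ \nu_{v_i^jx}(B_i)<\nu_x(B_i)\ \text{ for all integers }0<|j|\le M\big\}.
\]
If $0<j\le M$, then $x$ and $v_i^jx$ cannot both lie in $Z_i$. So the sets $v_i^{-j}Z_i$ with $0\le j\le M$ are disjoint, and \eqref{INV} gives $\nu(Z_i)\le M^{-1}+e^{-L\Lambda}$. We discard the sets $Z_i$.

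For each remaining $x$ there are integers $0<|j_i|\le M$ with $\nu_{v_i^{j_i}x}(B_i)\ge\nu_x(B_i)$. Put $B_i':=\Ad(v_i^{-j_i})B_i$. Then $\vol B_i'=\vol B_i$ and $\exp(B_i)v_i^{j_i}x=v_i^{j_i}\exp(B_i')x$. By \eqref{INV} and \eqref{eq:floor},
\begin{equation}\label{eq:rot}
D_x(B_i')\ge\tfrac12D_x(B_i).
\end{equation}
Define
\[
\Sigma_0:=B(p+T\one-T\be_\beta),\qquad\Sigma_i:=\Sigma_{i-1}+B_i'\quad(1\le i\le q).
\]
We claim that
\begin{equation}\label{eq:incl}
M^{-C}B(p)\subset\Sigma_{i-1}\cap B_i',\qquad M^{-C}B(p+T\one)\subset\Sigma_q.
\end{equation}
The first inclusion holds because $\|\Ad(v_i^{j_i})\|\ll M^N$. For the second, it suffices to consider $y\in\fg_\beta$ with $\|y\|\le\rho e^{T\Lambda}$. Since the $j_i$ are non-zero integers, \eqref{eq:dom} lets us write
\[
y=\sum_i\frac{(-j_i)^{k_i}}{k_i!}(\ad w_i)^{k_i}y_i,\qquad y_i\in\fg_{\gamma_i},\quad\|y_i\|\ll\rho e^{T\Lambda}.
\]
Then $y$ is the $\fg_\beta$-component of $\sum_i\Ad(v_i^{-j_i})y_i$. This sum lies in $C(B_1'+\cdots+B_q')$. Its other components have norm $O(M^N\rho e^{T\Lambda})$, so together they lie in $M^C\Sigma_0$. This proves \eqref{eq:incl}.

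The tuple $(j_1,\ldots,j_q)$ depends on $x$, but it takes at most $(2M)^N$ values. For every value we apply Lemma \ref{lem:local}, with $M^{N+1}$ in place of $M$: part (iii) to the pairs $(\Sigma_{i-1},B_i')$, and part (ii) to the inclusions \eqref{eq:incl}. The total exceptional measure is $O(1/M)$. Using also the trivial bound $D_x(M^{-C}B)\le M^{CN}D_x(B)$, we obtain
\[
D_x(\Sigma_{i-1})\,D_x(B_i')\le M^CD_x(B(p))\,D_x(\Sigma_i),\qquad D_x(\Sigma_q)\le M^CD_x(B(p+T\one)).
\]
Multiplying these inequalities and using \eqref{eq:rot}, we conclude that
\[
D_x(\Sigma_0)\prod_{i=1}^qD_x(B_i)\le M^C\,D_x(B(p))^q\,D_x(B(p+T\one)).
\]
This is (F5), and the proof of Lemma \ref{lem:F} is complete.\qed

\section{Sharpness and consequences}\label{sec:sharp}

Fix $z\in\fa_U^+$ with $\lfloor z\rfloor=1$. Since $0$ lies on the boundary of the cone, $\|z\|\ge1$.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
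Take $t_j:=j\Delta z$, so that $\Delta_r(t_1,\ldots,t_r)=\Delta$. Put $b:=g_{\Delta z}$ and $\eps:=\|\Ad b\|^{-1}$. Then $\eps^2=e^{-C_*\Delta}$, where $C_*:=2\max_{\alpha\in\Phi}\alpha(z)$. Fix a non-constant real function $\psi$ with $\|\psi\|_\Lip\le1$. For $1\le j\le r/2$, set
\[
\phi_{2j-1}:=e^{\mathrm i\eps\,\psi\circ b},\qquad\phi_{2j}:=e^{-\mathrm i\eps\psi},
\]
and set $\phi_r:=1$ if $r$ is odd. By \eqref{eq:lip}, we have $\|\phi_j\|_\infty=\|\phi_j\|_\Lip=1$. Consecutive factors cancel, so $\prod_j\phi_j\circ g_{t_j}\equiv1$. On the other hand,
\[
\mu(\phi_{2j-1})\mu(\phi_{2j})=\iint\cos\big(\eps(\psi(x)-\psi(y))\big)\,d\mu(x)\,d\mu(y)\in[0,1-c_2\eps^2]
\]
for some $c_2=c_2(\psi)>0$. There are at least $r/3$ such pairs. So the error is at least $1-e^{-c_2\eps^2r/3}\gg\min(1,r\eps^2)$.
\end{proof}

The cone cannot be enlarged in general. Let $U$ be the upper triangular unipotent subgroup of $\SL_n(\bR)$, so that $\fa_U^+$ is given by the inequalities $t_1+\cdots+t_k>0$ for $1\le k<n$. If one of these sums stays bounded above, then every lattice $g_tu\bZ^n$ meets $\bR^k\times\{0\}$ in a non-zero vector of bounded length. This rules out equidistribution.

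\begin{corollary}\label{cor:haar}
There exist $C,\delta>0$ such that for all $r\ge2$, all $t_1,\ldots,t_r\in\fa$ and all bounded Lipschitz $\phi_1,\ldots,\phi_r$,
\[
\Big|\mu\Big(\prod_{i=1}^r\phi_i\circ g_{t_i}\Big)-\prod_{i=1}^r\mu(\phi_i)\Big|\le C\,r\,S(\phi_1,\ldots,\phi_r)\,e^{-\delta\min_{i\ne j}\|t_i-t_j\|}.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{ThmB} to the elements $t_i+Tz$, with $h=1$ and one fixed base point, and let $T\to\infty$. The separation parameter equals $\min_{i\ne j}\|t_i-t_j\|$ for large $T$. By \eqref{EQ1}, applied to the function $\prod_i\phi_i\circ g_{t_i}$, the integral tends to $\mu(\prod_i\phi_i\circ g_{t_i})$.
\end{proof}

For $f\in L^1(U)$, let $\operatorname{osc}_f(\eps)$ be the supremum of $\int_U|f(vu)-f(u)|\,du$ over all $v$ in the $\eps$-ball about the identity in $U$.

\begin{corollary}
Put $\delta':=\delta/(1+\dim U)$, with $\delta$ as in Theorem \ref{th:general}. For every $f\in L^1(U)$ supported in $Q$, the left-hand side in Theorem \ref{th:general} is
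\[
\ll_{Q,\Omega}\ r\,\|f\|_{L^1}\,S(\phi_1,\ldots,\phi_r)\,e^{-\delta'\Delta_r}+\operatorname{osc}_f\big(e^{-\delta'\Delta_r}\big)\prod_{i=1}^r\|\phi_i\|_\infty.
\]
\end{corollary}

\begin{proof}
Let $\eps:=e^{-\delta'\Delta_r}$, and let $\theta$ be the normalized indicator function of the ball of radius $\eps/2$ in $U$. The function $f_\eps:=\theta*\theta*f$ satisfies $\|f-f_\eps\|_{L^1}\le\operatorname{osc}_f(\eps)$. It is a matrix coefficient of the regular representation, and
\[
\|f_\eps\|_W\le\|\theta\|_{L^2}\|\theta*f\|_{L^2}\ll\eps^{-\dim U}\|f\|_{L^1}.
\]
Now apply Theorem \ref{th:general} to $f_\eps$, which is supported in the closed $1$-neighbourhood of $Q$.
\end{proof}

\end{document}
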